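\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\noindent\textbf{Proof.} }{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\M}{\mathsf M}
\newcommand{\Law}{\mathscr L}
\newcommand{\e}{\mathbf e}

\begin{document}

\begin{center}
{\large\textbf{Equivalence and singularity of the laws of differential equations\\ driven by fractional Brownian motion}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent\textbf{Abstract:} We determine when two equations $dX=b(X)dt+\sum_iV_i(X)dB^i$, driven by fractional Brownian motions with Hurst parameter $H>\frac14$, have equivalent laws on path space. The dimension and the numbers of noises are arbitrary. For elliptic equations and $H\ge\frac12$, the laws are equivalent if and only if the tensors $\sum_iV_i\otimes V_i$ agree. For $H<\frac12$, a single trajectory also reveals the tensor $\sum_{i,j}V_i\otimes V_j\otimes[V_i,V_j]$, through a cubic variation, and these two tensors form a complete set of invariants. The classification extends to hypoelliptic equations of constant rank.

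\medskip\noindent\textbf{Key words:} fractional Brownian motion, weighted power variations, absolute continuity, rough differential equation, Malliavin calculus, torsion.

\medskip\noindent\textbf{Mathematics Subject Classification:} 60G22, 60G30, 60H07, 60L20.}

\section{Introduction}

Power variations are the standard device for extracting, from one trajectory of a process, information about the equation that produced it. This paper determines how much information there is to extract, by variations or by any other means, when the noise is a fractional Brownian motion.

Let $B$ be an $m$-dimensional fractional Brownian motion with Hurst index $H\in(\frac14,1)$, and consider in $\R^d$ the equation
\begin{equation}\label{sde}
dX_t=b(X_t)\,dt+\sum_{i=1}^mV_i(X_t)\,dB^i_t,\qquad X_0=x_0,\quad t\in[0,1].
\end{equation}
It is understood in the Young, Stratonovich or rough path sense according as $H>\frac12$, $H=\frac12$ or $H<\frac12$. For $H\le\frac14$ it has no canonical meaning in general \cite{CQ}. Let $\sigma$ be the matrix with columns $V_1,\dots,V_m$, and put
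\[
a=\sum_iV_i\otimes V_i=\sigma\sigma^T,\qquad \tau=\sum_{i,j}V_i\otimes V_j\otimes[V_i,V_j],
\]
where $[V_i,V_j]=(\nabla V_j)V_i-(\nabla V_i)V_j$. Our standing assumption is the following.

\medskip\noindent$(\mathbf H)$\quad\textit{The fields $b,V_1,\dots,V_m$ belong to $C_b^\infty$, the matrix $a$ has constant rank $p\geq1$, and its non-zero eigenvalues are bounded away from zero.}

\medskip
Let $P$ be the law of $X$ on $C([0,1];\R^d)$. A tilde refers to a second equation of the same type, with the same $H$ and $x_0$ and possibly another number $\tilde m$ of noises. Anything that can be estimated consistently from the trajectory takes the same value on equivalent laws. So the problem is to decide when $P$ and $\tilde P$ are equivalent.

We first recall the answer for elliptic equations with $H=\frac12$. The quadratic variation of $X$ gives $\int_0^\cdot a(X_s)ds$. Conversely, if $a=\tilde a$, then $P$ and $\tilde P$ are equivalent, by Girsanov's theorem and because an adapted rotation of a Brownian motion is a Brownian motion.

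For $H\ne\frac12$ this rotation invariance is lost, and $P$ depends on $\sigma(x)\sigma(y)^T$ for $x\neq y$. The results we know of are of three kinds.
\begin{itemize}
\item With $\sigma$ fixed, the drift can be changed by the Girsanov theorem of Decreusefond and \"Ust\"unel \cite{DU}; see also Nualart and Ouknine \cite{NO}.
\item For Gaussian processes there are sharp criteria of equivalence; see Cheridito \cite{Ch}, Baudoin and Nualart \cite{BN} and van Zanten \cite{vZ}.
\item The matrix $a$ can still be recovered from quadratic variations. For limit theorems and statistical consequences, see Berzin and Le\'on \cite{BL}, Liu and Tindel \cite{LT}, Brouste and Fukasawa \cite{BF} and the survey \cite{ABP}.
\end{itemize}
None of these compares two equations with the same $a$ and different vector fields.

The study of weighted variations by Nourdin, Nualart and Tudor \cite{NNT} suggests that the answer should depend on $H$. They show that, for small $H$, such sums converge to integrals of \emph{derivatives} of the weight. The simplest instance goes back to Gradinaru, Russo and Vallois \cite{GRV}: if $m=1$ and $H<\frac12$, then
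\begin{equation}\label{grv}
n^{4H-1}\sum_{k=1}^nf(B_{t_{k-1}})(\Delta_kB)^3\longrightarrow-\frac32\int_0^1f'(B_s)\,ds .
\end{equation}
Here and below, $n$ runs over the powers of two, $t_k=k/n$ and $\Delta_kB=B_{t_k}-B_{t_{k-1}}$. One may therefore expect a trajectory of (\ref{sde}) to betray some derivatives of $\sigma$. Our main result says exactly which ones.

\begin{theorem}\label{main}
Let both equations satisfy $(\mathbf H)$. Suppose that $V_1,\dots,V_m$ and their iterated brackets span $\R^d$ at every point, as is the case when $a$ is invertible.
\begin{description}
\item[1.] Assume that $\frac12\le H<1$. Then $P$ and $\tilde P$ are equivalent if and only if
\begin{equation}\label{A}
a=\tilde a\qquad\text{and}\qquad b(x)-\tilde b(x)\in\operatorname{Im}a(x)\ \text{ for all }x.
\end{equation}
\item[2.] Assume that $\frac14<H<\frac12$. Then $P$ and $\tilde P$ are equivalent if and only if (\ref{A}) holds and $\tau=\tilde\tau$.
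\end{description}
These conditions are sufficient without the bracket assumption, and they are necessary already for $P\ll\tilde P$. The laws are mutually singular if $a(x_0)\ne\tilde a(x_0)$, or if $H<\frac12$ and $\tau(x_0)\ne\tilde\tau(x_0)$.
\end{theorem}

\noindent\textbf{Remark 1.} When $a$ is invertible, $\tau$ is, up to sign and the position of indices, the torsion of the connection attached to $\sigma$ by Le Jan and Watanabe \cite{LW}; see Elworthy, Le Jan and Li \cite{ELL}. Thus the measure class of an elliptic fractional diffusion amounts to a Riemannian metric if $H\ge\frac12$, and to a Riemannian metric with a compatible connection if $H<\frac12$.

\medskip\noindent\textbf{Remark 2.} The thresholds have a simple heuristic explanation. On an interval of length $\ell$, a torsion changes the law of the increments by a relative amount $\ell^H$. There are $1/\ell$ such intervals, so this scale carries an information $\ell^{2H-1}$. The remaining features of $\sigma$ act at order $\ell^{2H}$ and carry $\ell^{4H-1}$, which is summable over dyadic scales exactly when $H>\frac14$.

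\medskip
The two invariants are read from the trajectory as follows. We write $x\wedge y=x\otimes y-y\otimes x$.

\begin{proposition}\label{var}
Assume $(\mathbf H)$ and let $t\in[0,1]$. The following limits in $n$ hold in probability.
\begin{description}
\item[1.] For every $H>\frac14$, we have $n^{2H-1}\sum_{k\le nt}\Delta_kX\otimes\Delta_kX\to\int_0^ta(X_s)ds$.
\item[2.] If $\frac14<H<\frac12$, then for every integer $L\ge2$,
\begin{equation}\label{cubic}
n^{4H-1}\sum_{L\le k\le nt-L}(\Delta_kX\wedge\Delta_{k+1}X)\otimes(X_{t_{k+L}}-X_{t_{k-L}})\longrightarrow\int_0^t\tau_L(X_s)\,ds .
\end{equation}
The functions $\tau_L$ are continuous and converge uniformly, as $L\to\infty$, to $\kappa_H\tau$, where
\[
\kappa_H=\frac{2(1+4H)}\pi\,\Gamma(2H+1)^2\sin^2(\pi H)\int_0^\infty\frac{(1-\cos\lambda)^2}{\lambda^{2+4H}}\,d\lambda>0 .
\]
\end{description}
\end{proposition}

The difficult part of Theorem \ref{main} is that nothing else can be read when $H<\frac12$. Let $a^+$ be the Moore--Penrose inverse of $a$, and set $\omega(x)[w]=(\partial_w\sigma)\sigma^Ta^+(x)$ for $w\in\R^d$. Choose a $d\times p$ matrix $e_0$ with $e_0e_0^T=a(x_0)$, and define
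\[
de_t=\omega(X_t)[dX_t]\,e_t,\qquad Y_t=\int_0^te_s^Ta^+(X_s)\sigma(X_s)\,dB_s .
\]
Then $dX=b\,dt+e\,dY$. The process $Y$ is the anti-development of $X$ in the moving frame $e$.

\begin{theorem}\label{anti}
Assume $(\mathbf H)$ and $\frac14<H<\frac12$. Then the law of $Y$ is equivalent to that of a $p$-dimensional fractional Brownian motion.
\end{theorem}

Two special cases of Theorem \ref{main} deserve to be stated.

\begin{corollary}\label{cor}
Assume $(\mathbf H)$, with $a$ invertible.
\begin{enumerate}
\item Let $d=1$ and $\psi(x)=\int_{x_0}^xa(y)^{-1/2}dy$. For all $m$ and all $H>\frac14$, the law of $\psi(X)$ is equivalent to that of a fractional Brownian motion. Hence $\psi(X)$ has every almost sure property of that process. It also satisfies the limit theorems of \cite[Theorem 1]{NNT}, with convergence in probability in place of convergence in $L^2$.
\item Let $m=d$ and $\tilde\sigma=\sigma O$, where $O(x)$ is orthogonal. If $H\ge\frac12$, then $P$ and $\tilde P$ are equivalent. If $H<\frac12$, they are equivalent if and only if $O$ is constant.
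\end{enumerate}
\end{corollary}

The use of the Le Jan--Watanabe connection to filter out redundant noise comes from the Brownian theory \cite{EY,ELL}, where $Y$ is exactly a Brownian motion. Here we prove instead an entropy bound on short intervals, by integrating by parts in directions that leave the trajectory unchanged. This gives one half of Theorem \ref{anti}. For the other half we erase the memory of the redundant noise at the times $t_k$. This creates no new null set and, as $n\to\infty$, brings the law close to the Gaussian one in total variation.

\section{Preliminaries and notation}

We write $y_{s,t}=y_t-y_s$, also when $t<s$. The $\e_j$ are canonical basis vectors. We fix $\alpha<H$, close enough to $H$ that $2\alpha>H$ and
\begin{equation}\label{alpha}
\begin{cases}
2\alpha>H+\frac12&\text{if }H>\frac12,\\
\varepsilon:=3\alpha-H-\frac12>0,\quad 5\alpha>4H,\quad 4H-2\alpha<1&\text{if }H<\frac12.
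\end{cases}
\end{equation}
In the second case we put $\nu=\frac12-H$. Then $\alpha>\frac14>\nu$ and $\varepsilon\le\min(\alpha-\nu,2\alpha-\frac12)$.

For $0<\theta<1$, let $I^\theta$ be the Riemann--Liouville integral based at $0$, and $\mathsf D^\theta$ its inverse. If $f$ and $v$ are H\"older of order greater than $\theta$, Marchaud's formula gives
\begin{equation}\label{march}
\mathsf D^\theta(fv)(t)=f_t\,\mathsf D^\theta v(t)+\frac\theta{\Gamma(1-\theta)}\int_0^t\frac{(f_t-f_r)v_r}{(t-r)^{1+\theta}}\,dr .
\end{equation}

We realize $B$ on the whole line by the Mandelbrot--van Ness formula, from a Brownian motion $W$ whose increments generate the filtration $(\F_t)$. Except in Proposition \ref{var}, the normalization of $B$ plays no role. We choose it so that, for $s,t\ge0$,
\begin{equation}\label{dec}
B_{s,s+t}=R^s_t+g^s_t,\qquad R^s_t=\frac1{\Gamma(H+\frac12)}\int_s^{s+t}(s+t-r)^{H-\frac12}dW_r .
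\end{equation}
The process $R^s$ is independent of $\F_s$ and has the law of $R:=R^0$. The memory $g^s$ is $\F_s$-measurable. It satisfies $|\dot g^s_t|+t|\ddot g^s_t|\le Ct^{\alpha-1}$ on $(0,1]$, where $C$ is random with Gaussian tails. For $H<\frac12$, the prediction formula (see \cite{NP,Ha}) reads $g^s=\mathcal M_s[B]$, where $\mathcal M_s[y]_0=0$ and
\[
\dot{\mathcal M}_s[y]_t=\frac{\sin\pi\nu}{\pi\,t^\nu}\int_0^\infty\partial_x\Big(\frac{x^\nu}{x+t}\Big)\,y_{s-x,s}\,dx .
\]
The derivative under the integral is at most $2x^{\nu-1}/(x+t)$ in modulus. So, for $0<\theta<1-\nu$,
\begin{equation}\label{mem}
|y_{s-x,s}|\le x^\theta\ \text{ for all }x>0\quad\Longrightarrow\quad|\dot{\mathcal M}_s[y]_t|\le Ct^{\theta-1}.
\end{equation}
In the same way, if
\[
\|y\|_s:=\sup_{x>0}\frac{|y_{s-x,s}|}{x^\alpha+x^{1/2}},
\]
then $|\dot{\mathcal M}_s[y]_t|\le C\|y\|_st^{\alpha-1}$ for $t\le1$. Almost surely, $\sup_{0\le s\le1}\|B\|_s<\infty$.

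We use three groups of known facts.

\smallskip\noindent\textit{(a) Girsanov's theorem} \cite[Chapter 7]{LS}, \cite{Fo}. Let $W'$ be a Brownian motion in some filtration, and let $u$ be adapted with $\int_0^T|u|^2dt<\infty$ a.s. Then the law of $W'+\int_0^\cdot u$, conditionally on the initial $\sigma$-field, is absolutely continuous with respect to the Wiener measure. The relative entropy of its unconditional law is at most $\frac12E\int_0^T|u|^2dt$. If $H<\frac12$, then $\int_0^\cdot u=I^{1-\nu}(I^\nu u)$ with $I^\nu u$ adapted and square integrable. Hence the same absolute continuity holds for $R+\int_0^\cdot u$ with respect to $R$, and for $B+\int_0^{\cdot\vee0}u$ with respect to $B$.

\smallskip\noindent\textit{(b) Rough equations, $H<\frac12$} \cite{CQ,FV}. The lifts of the dyadic piecewise linear approximations of $B$ converge a.s. to a geometric rough path $\mathbf B=(B,\mathbf B^2,\mathbf B^3)$, whose $\alpha$-H\"older norm has all moments. Solutions of equations with $C_b^\infty$ coefficients depend continuously on the lift. They have the usual Taylor expansions, with remainders controlled by a polynomial in that norm. Adding an absolutely continuous path to $B$ translates the lift. So the solution driven by $B+\int u$ is given by the same Borel function of the driving path as the solution driven by $B$.

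The Jacobian $J$ of the flow and its inverse have $\alpha$-H\"older norms with all moments \cite{CLL}. Solutions are Malliavin differentiable, their derivatives being given by variation of constants \cite[Chapter 11]{FV}, \cite{In}.

All this also applies to the driver $(R,g)$, when $g$ is deterministic and $|\dot g_t|\le Mt^{\alpha-1}$. Indeed, this driver differs from $(B,0)$ by a path whose variation on $[s,t]$ is at most $C(t-s)^\alpha$, where $C$ has Gaussian tails. The bound of \cite{CLL} on $J^{\pm1}$ is exponential in a counting function $N$ that has all exponential moments, and the translation replaces $N$ by at most a constant times $1+N+C$.

\smallskip\noindent\textit{(c) Malliavin calculus} \cite{Nu}. Let $D$ and $\delta$ be the derivative and the divergence with respect to $W$. Then
\[
E[F\delta(v)]=E\langle DF,v\rangle,\qquad F\delta(v)=\delta(Fv)+\langle DF,v\rangle,\qquad E\delta(v)^2\le E\|v\|^2+E\|Dv\|^2 .
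\]

In the three lemmas below, $\frac14<H<\frac12$. Shifting $W$ by $\int_0^\cdot v$, with $v\in L^2[0,T]$ and $T\le1$, shifts $R$ by $h=I^{1-\nu}v$. This path has finite $q$-variation whenever $1/q<H+\frac12$. So $\int f\,dh$ is a Young integral for every $\alpha$-H\"older $f$.

\begin{lemma}\label{op}
Let $f$ be $\alpha$-H\"older with seminorm $[f]_\alpha$, and with values in matrices or in a Hilbert space. Then $\int_0^\cdot f\,dh=I^{1-\nu}\M_fv$, where
\[
\M_fv(t)=f_tv_t+\int_0^tk_f(t,r)v_r\,dr,\qquad|k_f(t,r)|\le C[f]_\alpha(t-r)^{\alpha-1}.
\]
In particular, $\M_f$ is bounded on $L^2[0,T]$ and $\M_{f}\M_{f'}=\M_{ff'}$.
\end{lemma}

\begin{proof}
For smooth $v$ vanishing near $0$, we have $\dot h=\mathsf D^\nu v$ and $\M_fv=I^\nu(f\,\mathsf D^\nu v)$. By (\ref{march}), this has the stated form with
\[
k_f(t,r)=\frac{\nu\sin\pi\nu}\pi\int_r^t(t-w)^{\nu-1}(w-r)^{-1-\nu}(f_r-f_w)\,dw .
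\]
The bound follows from $\alpha>\nu$. The general case follows by density, and the last identity is the associativity of Young integrals.
\end{proof}

The next lemma extends (\ref{grv}). Its proof uses the discrete sewing method of Liu and Tindel \cite{LT}.

\begin{lemma}\label{sums}
Let $F$ be a centered functional of the increments of $B$ on $[-L,L]$, lying in a finite sum of Wiener chaoses. Let $F_k$ be the same functional evaluated at $n^HB_{t_k,t_k+\cdot/n}$. Then $\gamma(F)=\lim_{N\to\infty}E[B_{-N,0}F]$ exists. Moreover, for sums over any interval of integers in $[0,n)$:
\begin{enumerate}
\item If $G$ has $\alpha$-H\"older paths, then $\sum_kG_{t_k}F_k=O_P(n^{1-\alpha})$.
\item If in addition $G_{s,t}=G'_sB_{s,t}+O(|t-s|^{2\alpha})$ a.s., with $G'$ $\alpha$-H\"older, then
\[
\sum_kG_{t_k}F_k=n^{-H}\sum_kG'_{t_k}\gamma(F)+O_P(n^{1/2}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
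\textit{Step 1: covariances.} Let $\phi,\phi'$ be step functions supported in $[k-L,k+L]$ and $[l-L,l+L]$, with $|k-l|>2L$. The covariance of $\int\phi\,dB$ and $\int\phi'dB$ is at most $C|k-l|^{2H-2}\|\phi\|_{L^1}\|\phi'\|_{L^1}$. Since $H<\frac12$, we also have $\|\phi\|_{L^2}\le C\|\int\phi\,dB\|_2$. The maximal correlation between two Gaussian spaces equals that between the $\sigma$-fields they generate \cite[Chapter 10]{Ja}. Hence any functionals $\Phi_k,\Phi_l$ of the increments on these two windows satisfy
\begin{equation}\label{cov}
|\mathrm{Cov}(\Phi_k,\Phi_l)|\le C(1+|k-l|)^{2H-2}\|\Phi_k\|_2\|\Phi_l\|_2 .
\end{equation}
The right-hand side is summable in $k-l$. Summing over unit increments shows that $\gamma=\gamma(F)$ exists and that $E[B_{-N,0}F]=\gamma+O((1+N)^{2H-1})$.

\textit{Step 2: blocks.} Let $I=[j,j+\ell)$ be a dyadic block of integers. Summing over those $k\in I$ that lie in the given range, put
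\[
\Sigma_I=\sum_kF_k,\qquad\Sigma'_I=\sum_k\big(B_{t_j,t_k}F_k-n^{-H}\gamma\big).
\]
By (\ref{cov}), $\|\Sigma_I\|_2\le C\ell^{1/2}$. We claim that $\|\Sigma_I'\|_2\le C\ell^{1/2}(\ell/n)^H$.

Work with one component of $B$, and let $v_k=n^HDB_{t_j,t_k}$, so that $\|v_k\|\le C\ell^H$. Then
\[
n^H\sum_kB_{t_j,t_k}F_k=\delta\Big(\sum_kF_kv_k\Big)+\sum_k\langle DF_k,v_k\rangle .
\]
On a finite sum of chaoses $\delta$ is bounded in $L^2$. So by (\ref{cov}) the first term has second moment at most $C\ell^{1+2H}$. Each $\langle DF_k,v_k\rangle$ is a functional of the same window as $F_k$, with norm at most $C\ell^H$. So the second term has variance at most $C\ell^{1+2H}$. Its mean differs from $\sum_k\gamma$ by $O(\ell^{2H})$, by Step 1. This proves the claim.

\textit{Step 3: sewing.} Put $A_I=G_{t_j}\Sigma_I+G'_{t_j}\Sigma_I'$. Let $I_1,I_2$ be the two halves of $I$, starting at the times $s<u$. Then
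\[
A_{I_1}+A_{I_2}-A_I=(G_{s,u}-G_s'B_{s,u})\Sigma_{I_2}+G'_{s,u}\Sigma'_{I_2}.
\]
The sum of these terms over the blocks of length $\ell$ is bounded by a fixed random constant times a variable with mean at most
\[
C(n/\ell)\,\ell^{1/2}(\ell/n)^{2\alpha}=Cn^{1/2}(\ell/n)^{2\alpha-1/2}.
\]
This is summable over dyadic $\ell\le n$, because $\alpha>\frac14$. The largest block has $A_I=O_P(n^{1/2})$, and a singleton has $A_{\{k\}}=G_{t_k}F_k-n^{-H}G'_{t_k}\gamma$. This gives point 2. For point 1, take $A_I=G_{t_j}\Sigma_I$; the blocks of length $\ell$ then contribute $n^{1-\alpha}\ell^{\alpha-1/2}$.
\end{proof}

We shall compare laws of paths, and so we need to know that the lift is a function of the path. The following lemma is close to the results on the trapezoid rule in \cite{LST}.

\begin{lemma}\label{lift}
Let $Y$ be a block of coordinates of the solution of a rough equation with drift and $C_b^\infty$ coefficients, driven by $B$. Let $\mathbf Y$ be its natural lift. Let $\tilde Y$ be another such process, of the same dimension. Then there is a Borel map $\Psi$ such that both $\mathbf Y=\Psi(Y)$ and $\tilde{\mathbf Y}=\Psi(\tilde Y)$ hold a.s.
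\end{lemma}

\begin{proof}
Let $Y'$ be the coefficient of $dB$ in $dY$. On the interval $[t_k,t_{k+1}]$, Taylor's expansion gives, uniformly in $k$,
\[
\operatorname{Anti}\mathbf Y^2=(Y'_{t_k})^{\otimes2}\operatorname{Anti}\mathbf B^2+G_{t_k}\mathbf B^3+o(1/n),\qquad\mathbf Y^3=(Y'_{t_k})^{\otimes3}\mathbf B^3+o(1/n).
\]
Here $\operatorname{Anti}$ is the antisymmetric part and $G$ is $\alpha$-H\"older. Both $\operatorname{Anti}\mathbf B^2$ and $\mathbf B^3$ are centered, and $\gamma$ vanishes on the second chaos. By Lemma \ref{sums}, the sums over $k$ of both expressions are $O_P(n^{1/2-2H}+n^{1-\alpha-3H})+o(1)$, and so tend to $0$.

By Chen's relation we obtain, in probability and for dyadic $t$,
\begin{align*}
\mathbf Y^2_{0,t}&=\lim_n\sum_{k<nt}\tfrac12(Y_{0,t_k}+Y_{0,t_{k+1}})\otimes Y_{t_k,t_{k+1}},\\
\mathbf Y^3_{0,t}&=\lim_n\sum_{k<nt}\big(\mathbf Y^2_{0,t_k}\otimes Y_{t_k,t_{k+1}}+Y_{0,t_k}\otimes\mathbf Y^2_{t_k,t_{k+1}}\big).
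\end{align*}
These formulas do not involve the equation. Define $\Psi$ by taking the limits along a subsequence on which they hold a.s. for both processes.
\end{proof}

Finally, we describe the moving frame. Under $(\mathbf H)$, $a^+$ belongs to $C_b^\infty$. For $\xi=(x,e)\in\R^d\times\R^{d\times p}$ and $y\in\R^p$, put
\[
\V(\xi)y=\big(ey,\ \omega(x)[ey]e\big),\qquad\V_0(\xi)=\big(b(x),\ \omega(x)[b(x)]e\big),\qquad U(\xi)=e^Ta^+(x)\sigma(x).
\]
Let $\mathcal O=\{(x,e):ee^T=a(x)\}$. Since $\omega[w]a+a\,\omega[w]^T=\partial_wa$, the flows of $\V_0$ and $\V y$ preserve $\mathcal O$. As $e$ is bounded on $\mathcal O$, we may cut off the three maps for large $|e|$.

On $\mathcal O$ we have $eU=\sigma$, $UU^T=I_p$ and $U^TU=\sigma^Ta^+\sigma$. Differentiating $eU=\sigma$ gives $e\,\partial_{\V y}U=\partial_{ey}\sigma\,(I_m-U^TU)$. Since $e$ is injective, the following property holds.

\medskip\noindent$(\mathbf F)$\quad\textit{The maps $\V_0,\V,U$ belong to $C_b^\infty$, the flows of $\V_0$ and $\V y$ preserve $\mathcal O$, and on $\mathcal O$,}
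\[
UU^T=I_p,\qquad(\partial_{\V y}U)\,U^T=0\quad\text{for all }y\in\R^p .
\]
The processes $\xi=(X,e)$ and $Y$ of the Introduction solve
\begin{equation}\label{sys}
d\xi=\V_0(\xi)\,dt+\V(\xi)\,dY,\qquad dY=U(\xi)\,dB,\qquad\xi_0\in\mathcal O,\quad Y_0=0 .
\end{equation}
We prove Theorem \ref{anti} for any system (\ref{sys}) satisfying $(\mathbf F)$. We write $U_t=U(\xi_t)$.

\section{Proof of the main results}

Let $\bar B$ and $\bar R$ be the $p$-dimensional versions of $B$ and $R$. The central estimate is an entropy bound which is of smaller order than the length of the time interval.

\begin{proposition}\label{ent}
Assume $(\mathbf F)$ and $\frac14<H<\frac12$. Let $T\le1$ and $\xi_0\in\mathcal O$. Let $g:[0,T]\to\R^p$ be deterministic, with $|\dot g_t|\le Mt^{\alpha-1}$. Consider
\begin{equation}\label{loc}
d\xi=\V_0(\xi)\,dt+\V(\xi)(dZ+dg),\qquad dZ=U(\xi)\,dR,\qquad Z_0=0 .
\end{equation}
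Then the laws on $[0,T]$ satisfy
\[
\operatorname{Ent}\big(\Law(Z)\,|\,\Law(\bar R)\big)\le C_MT^{1+2\varepsilon},
\]
where $C_M$ does not depend on $T$, $\xi_0$ or $g$.
\end{proposition}

\begin{proof}
Put $S=(R,g)$ and $\zeta=(\xi,Z)$. The letter $\Lambda$ denotes a random variable, changing from line to line, whose moments are bounded in terms of $M$, $H$, $\alpha$ and the coefficients.

\textit{Step 1: Malliavin derivatives.} Let $J$ be the Jacobian of the equation for $\zeta$. For $v\in L^2[0,T]$ and $h=I^{1-\nu}v$,
\begin{equation}\label{Dz}
\langle D\zeta_t,v\rangle=J_t\int_0^tJ_r^{-1}\binom{\V(\xi_r)}{I_p}U_r\,dh_r .
\end{equation}
Let $f$ be the integrand and $\varrho_t(r)=(t-r)_+^{-\nu}/\Gamma(1-\nu)$. By Lemma \ref{op}, the right-hand side equals $J_t\int_0^T\varrho_t\,\M_fv\,dr$. We have $\|\varrho_t-\varrho_s\|_{L^2}\le C|t-s|^H$. Using the bound on $k_f$, we get
\begin{equation}\label{Db}
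|D_r\zeta_t|\le\Lambda(t-r)^{-\nu}\mathbf 1_{r<t},\qquad\|D\zeta_t-D\zeta_s\|\le\Lambda|t-s|^\alpha .
\end{equation}
Formula (\ref{Dz}) also shows that
\begin{equation}\label{fiber}
\M_Uv=0\quad\Longrightarrow\quad\langle DZ_t,v\rangle=0\ \text{ for all }t .
\end{equation}

\textit{Step 2: expansion of the whitened process.} The map $I^\nu$ is injective and causal, and sends $R$ to $W$. It therefore suffices to bound the entropy of $\hat Z=I^\nu Z$ relative to the Wiener measure.

Fix $0\le s<t\le T$ and put $\eta=t-s$. Then
\[
\hat Z_{s,t}=\int_0^t\chi(r)\,dZ_r,\qquad\chi(r)=\frac{(t-r)^\nu-(s-r)_+^\nu}{\Gamma(1+\nu)},
\]
the integral being defined by parts. For $r$ on either side of $s$, Taylor's expansion at $s$ reads
\begin{equation}\label{tay}
Z_{s,r}=U_sR_{s,r}+\sum_{i=1}^{m+p}\sum_{j=1}^mG_i\e_j\int_s^rS^i_{s,w}\,dR^j_w+\mathcal E_r,\qquad|\mathcal E_r|\le\Lambda|r-s|^{3\alpha}.
\end{equation}
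Here $G_i$ is the derivative of $U$, at $\xi_s$, along the vector field that multiplies $dS^i$. With $N_c=\partial_{\V\e_c}U(\xi_s)$, we have $G_i=\sum_c(U_s)_{ci}N_c$ for $i\le m$, and $G_{m+c}=N_c$. By $(\mathbf F)$,
\begin{equation}\label{orth}
G_iU_s^T=0,\qquad\sum_{j\le m}G_j\e_j=\sum_cN_cU_s^T\e_c=0 .
\end{equation}

We integrate (\ref{tay}) against $\chi$. The first term gives $U_sW_{s,t}$. For the remainder, note that $|\chi'(r)|\le C(t-r)^{\nu-1}$ on $(s,t)$, that $|\chi'(r)|\le C\eta(s-r)^{\nu-2}$ on $(0,s)$, and that $\chi(0)\le C\eta s^{\nu-1}$. Since $3\alpha+\nu=1+\varepsilon$,
\[
\Big|\int_0^t\chi\,d\mathcal E\Big|=\Big|\chi(0)\mathcal E_0+\int_0^t\chi'\mathcal E\,dr\Big|\le\Lambda\eta T^\varepsilon .
\]

There remain the variables $\Xi^{ij}=\int_0^t\chi(r)S^i_{s,r}\,dR^j_r$. Put $w^i=\M^*_{S^i_{s,\cdot}}\mathbf 1_{[s,t]}$. By Lemma \ref{op}, if $R^j$ is replaced by $I^{1-\nu}v$ in the integrator, then $\Xi^{ij}$ becomes $\langle w^i,v\rangle$.

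If $i\ne j$, then $S^i$ is independent of $W^j$, and $\Xi^{ij}$ is conditionally the Wiener integral $\delta(w^i\e_j)$. If $i=j$, then $\Xi^{jj}=\frac12\int\chi\,d(R^j_{s,\cdot})^2$ is a quadratic functional of $W^j$. By the same computation, its kernel is the symmetrization of $Dw^j$. Hence $\Xi^{jj}=\delta(w^j\e_j)+E\Xi^{jj}$. The mean does not depend on $j$, so it cancels by the second identity in (\ref{orth}).

Lemma \ref{op}, applied to $S_{s,\cdot}$ and to $DS_{s,\cdot}$, gives
\begin{equation}\label{w}
|w^i(r)|+\|Dw^i(r)\|\le\Lambda\,\lambda(r),\qquad\lambda(r):=\eta\,(\eta+|r-s|)^{\alpha-1}.
\end{equation}
Fix a unit vector $z\in\R^p$ and put $v^0=\sum_iw^iG_i^Tz$. Moving the factor $z\cdot G_i\e_j$ inside $\delta$ produces the term $\langle D(z\cdot G_i\e_j),w^i\e_j\rangle$. By (\ref{Db}) and (\ref{w}), it is bounded by
\[
\Lambda\eta\int_0^s(s-r)^{\alpha-\nu-1}dr\le\Lambda\eta T^\varepsilon .
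\]
We have obtained
\begin{equation}\label{exp}
\big|z\cdot\hat Z_{s,t}-z\cdot U_sW_{s,t}-\delta(v^0)\big|\le\Lambda\eta T^\varepsilon .
\end{equation}
Moreover $|v^0(r)|+\|Dv^0(r)\|\le\Lambda\lambda(r)$, so that $\|\delta(v^0)\|_2\le C\eta^{1/2+\alpha}$.

\textit{Step 3: integration by parts.} The term $\delta(v^0)$ is much larger than $\eta$. We show that its conditional expectation given $Z$ is not. Let $\Pi_r=U_r^TU_r$ and $v^1=\M_\Pi v^0$. Since $U\Pi=U$, we have $\M_U(v^0-v^1)=0$. By (\ref{fiber}), for every smooth cylindrical functional $\Phi$ of $Z$,
\[
E[\Phi\,\delta(v^0-v^1)]=E\langle D\Phi,v^0-v^1\rangle=0 .
\]
Thus $E[\delta(v^0)\,|\,Z]=E[\delta(v^1)\,|\,Z]$.

The first identity in (\ref{orth}) gives $\Pi_sv^0=0$, and so $v^1=\M_{\Pi-\Pi_s}v^0$. The paths $\Pi-\Pi_s$ and $D(\Pi-\Pi_s)$ vanish at $s$ and are $\alpha$-H\"older, the second one by (\ref{Db}). We use Lemma \ref{op}, the bound $\lambda(r)\le\eta|r-s|^{\alpha-1}$ and $2\alpha<1$ to get
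\[
|v^1(u)|+\|Dv^1(u)\|\le\Lambda\Big(|u-s|^\alpha\lambda(u)+\int_0^u(u-r)^{\alpha-1}\lambda(r)\,dr\Big)\le\Lambda\eta\,|u-s|^{2\alpha-1}.
\]
This is square integrable in $u$, because $\alpha>\frac14$. Hence $\|\delta(v^1)\|_2\le C\eta T^{2\alpha-1/2}\le C\eta T^\varepsilon$.

Let $(\mathcal G_s)$ be the natural filtration of $Z$. As $\mathcal G_s\subset\F_s$, the term $U_sW_{s,t}$ has zero conditional mean. So (\ref{exp}) yields
\begin{equation}\label{key}
\big\|E[\hat Z_{s,t}\,|\,\mathcal G_s]\big\|_2\le C(t-s)T^\varepsilon .
\end{equation}

\textit{Step 4: conclusion.} By (\ref{key}), every simple $\mathcal G$-predictable process $u$ satisfies
\[
\Big|E\int_0^Tu\cdot d\hat Z\Big|\le CT^{1/2+\varepsilon}\|u\|_{L^2(\Omega\times[0,T])}.
\]
The Riesz theorem gives a predictable $\beta$, with $E\int_0^T|\beta|^2dt\le C^2T^{1+2\varepsilon}$, such that $\hat Z-\int_0^\cdot\beta$ is a continuous $\mathcal G$-martingale. By Step 2, $\|\hat Z_{s,t}-U_sW_{s,t}\|_2\le C(t-s)^{1/2+\alpha}$. So the quadratic variation of this martingale is $\int_0^tU_sU_s^Tds=tI_p$, and it is a Brownian motion. The entropy bound in (a) finishes the proof.
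\end{proof}

\subsection{Proof of Theorem \ref{anti}}

Extend $Y$ to negative times by $Y=U_0B$. Since $U_0U_0^T=I_p$, this part of $Y$ is a fractional Brownian motion. We prove that $\Law(Y)$ and $\Law(\bar B)$ are equivalent on $(-\infty,1]$.

\smallskip\textit{Step 1: $\Law(Y)\ll\Law(\bar B)$.} Put $g=U_0g^0=\mathcal M_0[Y]$ and $u_t=U_t^T(U_t-U_0)\dot g^0_t$. By (\ref{dec}),
\[
dY=U\,(dR+u\,dt)+dg\qquad\text{on }[0,1].
\]
Almost surely $|u_t|\le Ct^{2\alpha-1}$, which is square integrable. Conditionally on $\F_0$, the process $Y-g$ is therefore the component $Z$ of (\ref{loc}), driven by $R+\int u$. By (a), (b) and Proposition \ref{ent} with $T=1$, its conditional law is absolutely continuous with respect to $\Law(\bar R)$. On the other hand, given its past, $\bar B-\mathcal M_0[\bar B]$ has law $\Law(\bar R)$. The claim follows.

\smallskip\textit{Step 2: erasing the memory.} Define $(\xi^n,Y^n)$ recursively. Start with $\xi^n_0=\xi_0$ and $Y^n=U_0B$ on $(-\infty,0]$. On $[t_k,t_{k+1}]$, solve (\ref{loc}) from $\xi^n_{t_k}$, with noise $R^{t_k}$ and with $g=\mathcal M_{t_k}[Y^n]$. Put $Y^n_{t_k,t_k+t}=Z_t+g_t$. We claim that
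\begin{equation}\label{ac}
\Law(Y^n)\ll\Law(Y).
\end{equation}
Write $U^n=U(\xi^n)$. By (\ref{dec}), we have $dY^n=U^n(dB+u\,dt)$, where, for $s=t_k$ and $0<t\le1/n$,
\[
u_{s+t}=(U^n_{s+t})^T\Big(\dot{\mathcal M}_s[Y^n-U^n_sB]_t-U^n_{s,s+t}\,\dot g^s_t\Big).
\]
We show by induction on $k$ that $|u_{t_k+t}|\le Ct^{2\alpha-1}$, with a random constant that may depend on $n$. The second term in the bracket satisfies this bound. The first one vanishes if $k=0$.

Let $k\ge1$. By the induction hypothesis, $\int u$ is $2\alpha$-H\"older on $[0,s]$. Taylor's expansion then gives
\[
|Y^n_{s-x,s}-U^n_sB_{s-x,s}|\le Cx^{2\alpha}\qquad\text{for }x\le s .
\]
This remains true for $x>s$, since the left-hand side is $O(1+x^{1/2})$ and $2\alpha>\frac12$. As $2\alpha<1-\nu$, (\ref{mem}) completes the induction.

Thus $u$ is adapted and square integrable, and $(\xi^n,Y^n)$ solves (\ref{sys}) driven by $B+\int u$. Now (\ref{ac}) follows from (a) and (b).

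\smallskip\textit{Step 3: $\Law(\bar B)\ll\Law(Y)$.} Fix $M>0$. Let $Y^{n,M}$ coincide with $Y^n$ up to the first time $t_k$ at which $\|Y^n\|_{t_k}>M$. After that time, let it evolve with the conditional law of $\bar B$ given the past.

Before the switch, conditionally on $\F_{t_k}$, the next piece of $Y^{n,M}$ is $g+Z$, with $|\dot g_t|\le CMt^{\alpha-1}$. The next piece of a fractional Brownian motion with the same past is $g+\bar R$, with the same $g$. Proposition \ref{ent} bounds the relative entropy of these two laws. By convexity, the bound persists when we condition only on the past of $Y^{n,M}$. After the switch the relative entropy is zero. The chain rule gives
\[
\operatorname{Ent}\big(\Law(Y^{n,M})\,|\,\Law(\bar B)\big)\le n\cdot C_M'\,n^{-1-2\varepsilon}\longrightarrow0 .
\]
By Pinsker's inequality, $\Law(Y^{n,M})\to\Law(\bar B)$ in total variation.

Let $A$ be a null set for $\Law(Y)$, and let $A_M=A\cap\{y:\sup_{0\le s\le1}\|y\|_s\le M\}$. If $Y^{n,M}\in A_M$, then no switch has occurred and $Y^n\in A$. By (\ref{ac}), this event has probability zero. Letting $n\to\infty$, we see that $A_M$ is null for $\Law(\bar B)$. Letting $M\to\infty$, so is $A$. \hfill$\square$

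\subsection{Proof of Proposition \ref{var}}

Here the components of $B_1$ have variance one. We have $\Delta_kX=\sigma(X_{t_{k-1}})\Delta_kB+o(n^{-H})$, uniformly in $k$. Point 1 then follows from the law of large numbers for fractional Gaussian noise, after approximating $\sigma(X)$ uniformly by step processes.

We turn to point 2, and sum over repeated indices. For $|t-t_k|\le L/n$,
\[
X_{t_k,t}=V_i\,B^i_{t_k,t}+(\nabla V_j)V_i\int_{t_k}^tB^i_{t_k,r}\,dB^j_r+O(n^{-3\alpha}+n^{-1}),
\]
with the coefficients evaluated at $X_{t_k}$. So the $k$th summand in (\ref{cubic}) is a sum of cubic terms $n^{-3H}G_{t_k}F_k$, quartic terms $n^{-4H}G_{t_k}F_k$, and an error $O(n^{-5\alpha}+n^{-1-2\alpha})$. Each weight $G$ is a $C_b^\infty$ function of $X$. The errors are negligible by (\ref{alpha}).

By Lemma \ref{sums}, a cubic term contributes $\int_0^tG'_s\gamma(F)ds$ to the limit. By the same lemma applied to $F-EF$, a quartic term contributes $\int_0^tG_s\,EF\,ds$. This proves (\ref{cubic}) for some continuous $\tau_L$.

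To let $L\to\infty$, put $N_-=B_{-1,0}$, $N_+=B_{0,1}$ and $Q^{ij}=N_-^iN_+^j-N_-^jN_+^i$. On $[-1,1]$, the function $u\mapsto E[B^i_uB^i_{-L,L}]$ has derivative $O(L^{2H-1})$. Projecting on the first chaos, we deduce that
\begin{equation}\label{small}
|E[\Phi\,B_{-L,L}]|\le CL^{2H-1}\|\Phi\|_2
\end{equation}
for every functional $\Phi$ of the increments on $[-1,1]$. There are three kinds of terms.

The cubic terms have $F=Q^{ij}B^l_{-L,L}$. Since $EQ^{ij}=0$, Wick's formula and (\ref{small}) give $\gamma(F)=O(L^{2H-1})$.

The quartic terms in which the iterated integral comes from $\Delta_kX$ or $\Delta_{k+1}X$ have $EF=O(L^{2H-1})$, again by (\ref{small}).

The remaining quartic terms contribute
\[
V_i\otimes V_j\otimes(\nabla V_r)V_l\ E\Big[Q^{ij}\int_{-L}^LB^l_u\,dB^r_u\Big].
\]
The expectation equals $c_L(\delta_{il}\delta_{jr}-\delta_{ir}\delta_{jl})$, where
\[
c_L=\int_{-L}^L(\varphi_-\,d\varphi_+-\varphi_+\,d\varphi_-),\qquad\varphi_\pm(u)=E[B^1_uN_\pm^1].
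\]
Hence $\tau_L=c_L\tau+O(L^{2H-1})$, uniformly.

It remains to find the limit of $c_L$. Let $\phi(u)=\frac12(|u+1|^{2H}-|u|^{2H})$. Then $\varphi_-=\phi-\frac12$ and $\varphi_+=\phi(\cdot-1)+\frac12$. The function $\phi$ vanishes at infinity, and $\phi'\in L^1\cap L^2$. Therefore
\[
\lim_Lc_L=2\int_\R\big(\phi(u+1)-\phi(u)\big)\phi'(u)\,du=\frac1\pi\int_\R|\widehat{\phi'}(\lambda)|^2\,\frac{\sin\lambda}\lambda\,d\lambda .
\]
We have $|\widehat{\phi'}(\lambda)|^2=2\,\Gamma(2H+1)^2\sin^2(\pi H)\,|\lambda|^{-4H}(1-\cos\lambda)$. Since $(1-\cos\lambda)\sin\lambda$ is the derivative of $\frac12(1-\cos\lambda)^2$, an integration by parts gives $\lim_Lc_L=\kappa_H$. \hfill$\square$

\subsection{Proof of Theorem \ref{main} in the case $\frac14<H<\frac12$: sufficiency}\label{suff}

Assume (\ref{A}) and $\tau=\tilde\tau$. The difference $\tilde b-b$ equals $\tilde\sigma u$, where $u=\tilde\sigma^Ta^+(\tilde b-b)$ is bounded. By (a) and (b), applied in both directions, replacing $\tilde b$ by $b$ does not change the measure class of $\tilde P$. So we suppose that $\tilde b=b$.

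In coordinates,
\[
\tau^{ijr}=\sum_ka^{ik}(\partial_k\sigma\,\sigma^T)^{rj}-\sum_ka^{jk}(\partial_k\sigma\,\sigma^T)^{ri}.
\]
Consider the tensor
\begin{equation}\label{theta}
\Theta^{irj}=\sum_ka^{ik}\big(\partial_k\sigma\,\sigma^T-\partial_k\tilde\sigma\,\tilde\sigma^T\big)^{rj}.
\end{equation}
It is antisymmetric in $(r,j)$ because $a=\tilde a$, and symmetric in $(i,j)$ because $\tau=\tilde\tau$. A tensor with both properties vanishes. Hence $\omega[w]=\tilde\omega[w]$ for all $w\in\operatorname{Im}a$, that is, $\V=\tilde\V$ on $\mathcal O$.

It follows that both $(\V_0,\V,U)$ and $(\V_0,\V,\tilde U)$ satisfy $(\mathbf F)$. Solve (\ref{sys}) for each triple from the same $\xi_0=(x_0,e_0)$, and call the solutions $(\xi,Y)$ and $(\tilde\xi,\tilde Y)$. Since $eU=\sigma$ and $e\tilde U=\tilde\sigma$ on $\mathcal O$, the first components of $\xi$ and $\tilde\xi$ have laws $P$ and $\tilde P$.

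Now $\xi$ and $\tilde\xi$ solve the same rough equation $d\xi=\V_0\,dt+\V\,d\mathbf y$, with $\mathbf y=\mathbf Y$ and $\mathbf y=\tilde{\mathbf Y}$ respectively. By Lemma \ref{lift}, they are the images of $Y$ and $\tilde Y$ under one Borel map. By Theorem \ref{anti}, the laws of $Y$ and $\tilde Y$ are equivalent. Hence so are $P$ and $\tilde P$. \hfill$\square$

\subsection{Proof of Theorem \ref{main} in the case $H\ge\frac12$: sufficiency}

Assume (\ref{A}). Suppose first that $H=\frac12$. The It\^o correction is
\[
\tfrac12\sum_i(\nabla V_i)V_i=\tfrac12\Big(\operatorname{div}a-\sum_i(\operatorname{div}V_i)V_i\Big).
\]
So the two It\^o drifts differ by a bounded field with values in $\operatorname{Im}a$, and the classical Girsanov theorem applies.

Now let $H>\frac12$ and $\mu=H-\frac12$, so that $R=I^\mu W$.

\smallskip\textit{Step 1: rotations.} Let $O$ and $u$ be adapted and $\alpha$-H\"older, with $OO^T=I$ and $O_0$ deterministic. We claim that the law of $\int O\,dB+\int u\,dt$ is absolutely continuous with respect to that of a fractional Brownian motion.

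By (\ref{dec}), this process equals $O_0g^0+Z$, where
\[
Z=\int O\,dR+\int u'\,dt,\qquad u'=u+(O-O_0)\dot g^0 .
\]
The bounds on $\dot g^0$ and $\ddot g^0$ show that $u'$ is H\"older of order $2\alpha-1$, which exceeds $\mu$ by (\ref{alpha}). Hence $|\mathsf D^\mu u'(t)|\le Ct^{-\mu}$. Moreover,
\begin{equation}\label{rot}
Z=I^\mu\Big(\int_0^\cdot O\,dW+\int_0^\cdot\beta\,dt\Big),\qquad\beta_t=\mathsf D^\mu u'(t)+\frac\mu{\Gamma(1-\mu)}\int_0^t\frac{O_t-O_r}{(t-r)^{1+\mu}}\,dR_r .
\end{equation}
Indeed, for smooth $W$ vanishing near $0$, this is (\ref{march}). By Young's estimate, the part $\ell\le t-r\le2\ell$ of the last integral is at most $C[O]_\alpha[R]_\alpha\ell^{2\alpha-1-\mu}$, which is summable over dyadic $\ell\le1$. So this integral is bounded, and it is continuous with respect to the $(\alpha-\mu)$-H\"older norm of $W$. The Young integral $\int O\,dW$ is also continuous in that norm, since $2\alpha-\mu>1$. Thus (\ref{rot}) extends to Brownian paths.

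The integral $\int O\,dW$ is a limit of left Riemann sums. It is therefore an It\^o integral, and a Brownian motion by L\'evy's theorem. The process $\beta$ is adapted and square integrable. By (a), the law of $Z$ given $\F_0$ is absolutely continuous with respect to that of the process $R$ of the same dimension. Since $O_0g^0$ has the law of the corresponding memory, the claim follows from (\ref{dec}).

\smallskip\textit{Step 2: conclusion.} Let $B'$ be an $\tilde m$-dimensional fractional Brownian motion independent of $B$. Put
\[
O=\big(\tilde\sigma^Ta^+\sigma,\ \ I_{\tilde m}-\tilde\sigma^Ta^+\tilde\sigma\big)(X),\qquad u=\tilde\sigma^Ta^+(b-\tilde b)(X),
\]
and $\tilde B=\int O\,d(B,B')+\int u\,dt$. By (\ref{A}), we have $OO^T=I_{\tilde m}$, $\tilde\sigma O=(\sigma,0)$ and $\tilde\sigma u=b-\tilde b$. Hence $X$ solves the Young equation $dX=\tilde b(X)dt+\tilde\sigma(X)d\tilde B$. Step 1 gives $P\ll\tilde P$, and the converse follows by symmetry. \hfill$\square$

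\subsection{Proof of Theorem \ref{main}: necessity and singularity}

We first check that, under the bracket assumption, $X$ visits any non-empty open set with positive probability. By the Chow--Rashevskii theorem, there is a smooth control $h$ on $[0,1]$, constant near the endpoints and with $h_0=0$, which steers $\dot x=\sigma(x)\dot h$ from $x_0$ into that set. Shifting $B$ by $t\mapsto h(Kt\wedge1)$ preserves null sets. As $K\to\infty$, the shifted solution at time $1/K$ converges in probability to the endpoint of the controlled path, by scaling and by continuity of the solution map. This proves the assertion.

Suppose that $P\ll\tilde P$. Then convergence in $\tilde P$-probability implies convergence in $P$-probability. The statistics in Proposition \ref{var} depend only on the path, so their limits under the two models agree $P$-a.s. This gives $a(X_t)=\tilde a(X_t)$ for all $t$, $P$-a.s., and therefore $a=\tilde a$. If $H<\frac12$, we get in the same way $\tau_L=\tilde\tau_L$ for all $L$. Since $\kappa_H>0$, it follows that $\tau=\tilde\tau$.

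Next, let $\pi=I_d-aa^+$, so that $\pi\sigma=\pi\tilde\sigma=0$. The integral $\int_0^t\pi(X)dX$ equals $\int_0^t(\pi b)(X_s)ds$ under $P$, and $\int_0^t(\pi\tilde b)(X_s)ds$ under $\tilde P$. It is given by the same Borel function of the path under both laws. This follows from Riemann sums if $H>\frac12$, from trapezoid sums if $H=\frac12$, and from Lemma \ref{lift} if $H<\frac12$. Hence $\pi(b-\tilde b)=0$, which completes (\ref{A}).

Finally, suppose that $H<\frac12$ and $\tau(x_0)\ne\tilde\tau(x_0)$. Choose $L$ with $\tau_L(x_0)\ne\tilde\tau_L(x_0)$. Take a subsequence along which (\ref{cubic}) holds a.s., for all dyadic $t$ and for both models. Along any continuous path starting at $x_0$, the two limits differ for small $t$. So $P$ and $\tilde P$ are carried by disjoint sets. If $a(x_0)\neq\tilde a(x_0)$, argue in the same way with point 1 of Proposition \ref{var}. \hfill$\square$

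\subsection{Proof of Corollary \ref{cor}}

In point 1, the process $\psi(X)$ solves an equation of type (\ref{sde}) which satisfies $(\mathbf H)$, starts at $0$ and has $a\equiv1$. In dimension one $\tau$ vanishes, because $V_iV_j$ is symmetric in $(i,j)$ and $[V_i,V_j]$ is antisymmetric. Theorem \ref{main} then compares $\psi(X)$ with the solution of $d\tilde X=dB^1$, $\tilde X_0=0$. The convergences in law in \cite[Theorem 1]{NNT} hold jointly with the path, so they are stable. Stable convergence and convergence in probability are both preserved by an absolutely continuous change of measure.

In point 2, condition (\ref{A}) holds. This settles the case $H\ge\frac12$, and the case of constant $O$, for which $\tau=\tilde\tau$. If $H<\frac12$ and the laws are equivalent, then $\tau=\tilde\tau$. As shown in Section \ref{suff}, the tensor (\ref{theta}) then vanishes. Since $a$ is invertible, this means that $\sigma(\partial_kO)O^T\sigma^T=0$ for all $k$. Hence $O$ is constant. \hfill$\square$

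\begin{thebibliography}{99}\small
\bibitem{ABP} P. R. Alonso-Martin, H. Boedihardjo and A. Papavasiliou (2026). Statistical inference for fractional diffusions. arXiv:2604.03722.
\bibitem{BN} F. Baudoin and D. Nualart (2003). Equivalence of Volterra processes. \textit{Stochastic Process. Appl.} \textbf{107}, 327--350.
\bibitem{BL} C. Berzin and J. R. Le\'on (2008). Estimation in models driven by fractional Brownian motion. \textit{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{44}, 191--213.
\bibitem{BF} A. Brouste and M. Fukasawa (2018). Local asymptotic normality property for fractional Gaussian noise under high-frequency observations. \textit{Ann. Statist.} \textbf{46}, 2045--2061.
\bibitem{CLL} T. Cass, C. Litterer and T. Lyons (2013). Integrability and tail estimates for Gaussian rough differential equations. \textit{Ann. Probab.} \textbf{41}, 3026--3050.
\bibitem{Ch} P. Cheridito (2001). Mixed fractional Brownian motion. \textit{Bernoulli} \textbf{7}, 913--934.
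\bibitem{CQ} L. Coutin and Z. Qian (2002). Stochastic analysis, rough path analysis and fractional Brownian motions. \textit{Probab. Theory Related Fields} \textbf{122}, 108--140.
\bibitem{DU} L. Decreusefond and A. S. \"Ust\"unel (1999). Stochastic analysis of the fractional Brownian motion. \textit{Potential Anal.} \textbf{10}, 177--214.
\bibitem{ELL} K. D. Elworthy, Y. Le Jan and X.-M. Li (1999). \textit{On the Geometry of Diffusion Operators and Stochastic Flows}. Lecture Notes in Math. 1720, Springer.
\bibitem{EY} K. D. Elworthy and M. Yor (1993). Conditional expectations for derivatives of certain stochastic flows. \textit{S\'eminaire de Probabilit\'es XXVII}, Springer.
\bibitem{Fo} H. F\"ollmer (1986). Time reversal on Wiener space. In Lecture Notes in Math. 1158, Springer.
\bibitem{FV} P. Friz and N. Victoir (2010). \textit{Multidimensional Stochastic Processes as Rough Paths}. Cambridge University Press.
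\bibitem{GRV} M. Gradinaru, F. Russo and P. Vallois (2003). Generalized covariations, local time and Stratonovich It\^o's formula for fractional Brownian motion with Hurst index $H\ge\frac14$. \textit{Ann. Probab.} \textbf{31}, 1772--1820.
\bibitem{Ha} M. Hairer (2005). Ergodicity of stochastic differential equations driven by fractional Brownian motion. \textit{Ann. Probab.} \textbf{33}, 703--758.
\bibitem{In} Y. Inahama (2014). Malliavin differentiability of solutions of rough differential equations. \textit{J. Funct. Anal.} \textbf{267}, 1566--1584.
\bibitem{Ja} S. Janson (1997). \textit{Gaussian Hilbert Spaces}. Cambridge University Press.
\bibitem{LW} Y. Le Jan and S. Watanabe (1984). Stochastic flows of diffeomorphisms. In \textit{Stochastic Analysis (Katata/Kyoto, 1982)}, North-Holland.
\bibitem{LS} R. Liptser and A. Shiryaev (2001). \textit{Statistics of Random Processes I}, 2nd ed. Springer.
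\bibitem{LST} Y. Liu, Z. Selk and S. Tindel (2023). Convergence of trapezoid rule to rough integrals. \textit{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{59}, 1434--1462.
\bibitem{LT} Y. Liu and S. Tindel (2020). Discrete rough paths and limit theorems. \textit{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{56}, 1730--1774.
\bibitem{NNT} I. Nourdin, D. Nualart and C. A. Tudor (2010). Central and non-central limit theorems for weighted power variations of fractional Brownian motion. \textit{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{46}, 1055--1079.
\bibitem{Nu} D. Nualart (2006). \textit{The Malliavin Calculus and Related Topics}, 2nd ed. Springer.
\bibitem{NO} D. Nualart and Y. Ouknine (2002). Regularization of differential equations by fractional noise. \textit{Stochastic Process. Appl.} \textbf{102}, 103--116.
\bibitem{NP} C. J. Nuzman and H. V. Poor (2000). Linear estimation of self-similar processes via Lamperti's transformation. \textit{J. Appl. Probab.} \textbf{37}, 429--452.
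\bibitem{vZ} H. van Zanten (2007). When is a linear combination of independent fBm's equivalent to a single fBm? \textit{Stochastic Process. Appl.} \textbf{117}, 57--70.
\end{thebibliography}

\end{document}
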